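\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{questionx}[thmx]{Question}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\CP{\mathbb{CP}}

\title{A strongly fillable contact five-sphere without exact fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a contact structure on $S^5$ that is strongly fillable but has no exact, or even symplectically aspherical, filling. This answers the five-dimensional case of a question of Bowden, Gironella, Moreno and Zhou. The sphere is a Legendrian surgery on the link of the anticanonical cone over the first Hirzebruch surface. Adapting Zhou's approach to quotient singularities, we compare the Floer theory of a hypothetical filling with that of a reference filling. The comparison forces a count of holomorphic planes to be a non-constant Laurent polynomial solving a differential equation that has no such solution.
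\end{abstract}
\maketitle

\section{Introduction}
Contact manifolds can be sorted by the kind of symplectic manifold that they bound:
$$\{\text{Weinstein fillable}\}\subset\{\text{exactly fillable}\}\subset\{\text{strongly fillable}\}\subset\{\text{tight}\}.$$
The middle inclusion was shown to be strict by Ghiggini \cite{Gh} in dimension three and by Zhou \cite{Z1,Z2} in higher dimensions; see also Ghiggini and Niederkr\"uger \cite{GN}. These higher dimensional examples are links of terminal quotient singularities, and the fundamental group is central to the proofs. Bowden, Gironella, Moreno and Zhou \cite{BGMZ} showed that the other two inclusions are strict for reasons unrelated to topology: the last one on every sphere of dimension at least $5$, and the first one on every sphere of dimension at least $7$. They left the middle one as a problem.

\begin{questionx}[{\cite[\S1]{BGMZ}}]
For $n\ge2$, does $S^{2n+1}$ carry a contact structure that is strongly fillable but not exactly fillable?
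\end{questionx}

We answer this question in the lowest dimension. A strong filling is called \emph{aspherical} if its symplectic form vanishes on $\pi_2$. Exact fillings are aspherical.

\begin{thmx}\label{thm:main}
There is a strongly fillable contact structure on $S^5$ that has no aspherical filling.
\end{thmx}

No assumption is made on the first Chern class or the fundamental group of the filling. The contact structure is homotopically standard, since $S^5$ has only one almost contact class.

\begin{corx}\label{cor}
\leavevmode
\begin{enumerate}
\item The contact link of the anticanonical cone over the one-point blow-up of $\CP^2$ has no aspherical filling.
\item Every closed simply connected spin $5$-manifold carries a contact structure that is strongly but not exactly fillable.
\end{enumerate}
\end{corx}

Part (1) is a symplectic strengthening of the known fact that this cone is not smoothable \cite{Al}.

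\subsection{Beyond terminal singularities}
Our starting point is the method of \cite{Z2}. There the positive Floer complex of a hypothetical filling is filtered by the Conley--Zehnder index computed on the boundary. For a terminal singularity, neck-stretching shows that the leading terms of the differential and of the secondary coproduct do not depend on the filling. They can therefore be computed in a reference filling, and the resulting intersection numbers are played against integrality.

Terminal singularities cannot lead to $S^5$ by surgery. A Weinstein cobordism with positive end $S^5$ is $2$-connected, so its negative end has $c_1=0$. A terminal threefold singularity with this property is Gorenstein, hence a hypersurface singularity \cite{Re}, and its Milnor fiber is an exact filling.

We use a canonical singularity instead. Its link has exactly one Reeb orbit $\gamma$ of SFT degree zero, and so does a suitable surgery $\Sigma\cong S^5$ in the relevant range of periods. The leading terms now depend on the filling $W$, but only through the count $\psi_W$ of holomorphic planes asymptotic to $\gamma$, and they do so by universal polynomials. The reference filling is the resolution with a handle attached. Its count of planes is a non-constant Laurent series, so this one filling determines the polynomials. They turn out to be governed by
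\begin{equation}\label{eq:poly}
\Delta(\psi)=\psi^4-\psi^3-8\psi^2+36\psi-11,\qquad P(\psi)=8\psi-9.
\end{equation}
Both take odd values on $\Z$. Also, $\Delta$ is irreducible over $\Q$, because it is irreducible modulo $2$.

For an aspherical $W$, the count $\psi_W$ is an integer, so $\Delta(\psi_W)P(\psi_W)\neq0$. From this we obtain a class $h\in H^2(W;\Z)$ for which the count of planes weighted by $q^{h}$ is a non-constant Laurent polynomial. Writing $\theta=q\frac{d}{dq}$, it satisfies
\begin{equation}\label{eq:ode}
\Delta(\psi_W)\int_W h^3=\pm P(\psi_W)\,(\theta\psi_W)^3 .
\end{equation}
A comparison of orders of vanishing shows that this is impossible.

\subsection{Relation to earlier work}
Passing to a sphere by flexible surgery is the strategy of \cite{BGMZ}, and raising the degrees of chords by stabilization is an idea of Lazarev \cite{La}. Floer cylinders with punctures capped by planes go back to Bourgeois and Oancea \cite{BO}. Diogo and Lisi \cite{DL} computed with them on prequantization bundles, and Zhou \cite{Z3} recently used augmented Floer theory on such bundles to prove rigidity of fillings. The enumerative input is known: Chan, Lau and Tseng \cite{CLT} identified the relevant one-point invariants with the inverse mirror map, and the Yukawa coupling appears in \cite{HKR,HM}. We derive the formula that we need from Givental's theorem.

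\subsection*{Organization of the paper}
In \S\ref{s2} we study the link and its resolution. In \S\ref{s3} we construct $\Sigma$ and compute the symplectic cohomology of its reference filling. The comparison of fillings occupies \S\ref{s4}, and the main results are proved in \S\ref{s5}.

\section{Basics of the link and its resolution}\label{s2}

\subsection{Topology and Reeb dynamics}
Let $S$ be the blow-up of $\CP^2$ at a point. Let $\ell$ be the class of a line, $e$ the exceptional curve and $f=\ell-e$, so that $c:=c_1(S)=2\ell+f$. In the anticanonical embedding $S\subset\CP^8$, the only line is $e$.

Let $K$ be the disk bundle of the canonical bundle of $S$. It is a strong filling, with $c_1(K)=0$, of the link $L$ of the cone over $S$. Since $c$ is primitive, $L$ is simply connected and $H_2(L;\Z)=c^\perp\cong\Z$. We put $h=-\mathrm{PD}[S]\in H^2_c(K;\Z)$, so that $h|_S=c$.

Let $\phi$ be a generic affine function of the moment map of $S$. We take it close to $1$, with maximum equal to $1$ and attained at a fixed point outside $e$. Divide the torus-invariant Boothby--Wang form of period $1$ by $\phi$, and adjust $K$ accordingly. The Reeb field is then a generic element of the Lie algebra of the $3$-torus acting on $L$. Hence the complex structure of the cone is still cylindrical, all orbits are non-degenerate, and the simple ones are the fibers $\gamma_p$ over the four fixed points. We may assume that their periods lie in $[1,1.01]$.

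The Morse indices $\operatorname{ind}(p)$ for $1/\phi$ are $0,2,2,4$. The Conley--Zehnder index $\mu$, which in dimension five equals the SFT degree, satisfies
\begin{equation}\label{eq:cz}
\mu(\gamma_p^k)=2k-2+\operatorname{ind}(p)\quad(k\le5),\qquad \mu(\gamma_p^k)\ge9\quad(k\ge6).
\end{equation}
The equality is the Morse--Bott formula \cite{Bo}. The inequality holds because the mean index of $\gamma_p$ is close to $2$. We write $\gamma$ for the orbit of period $1$. It is the only orbit with $\mu=0$.

\subsection{Planes and the triple product}
For an almost complex structure that is generic on a compact part of the completion $\widehat K$, set
$$\psi_K=\sum_u\pm q^{h\cdot u},\qquad \kappa=\int_K h*h*h .$$
The sum runs over the rigid planes asymptotic to $\gamma$, and $*$ is the quantum product with a sphere $u$ weighted by $q^{h\cdot u}$.

\begin{proposition}\label{prop:yukawa}
For a suitable orientation of $\gamma$, we have $\psi_K\in q^{-1}+\Z[[q]]$ and
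$$\Delta(\psi_K)\,\kappa=P(\psi_K)(\theta\psi_K)^3.$$
\end{proposition}

\begin{proof}
Let $X$ be the fiberwise projective completion of $K$. Denote by $D_0$ the zero section, by $D_\infty=D_0+c$ the section at infinity, and by $\sigma$ the class of a fiber.

\emph{Step 1: closing up the planes.} For $A\in H_2(D_0)$, consider spheres of class $\sigma+A$ through a general point outside $K$, and stretch the neck along $L$. We keep the integrable structure on the neck and above it. The top level closes up to a curve of degree one in the projective cone over $S$. It passes through a general point, so it is the ruling through that point. The ruling has trivial normal bundle and is regular.

The Liouville flow covers a gradient flow of $\phi$. Thus a general ruling, viewed in the symplectization, joins the longest simple orbit to the shortest one, and its negative end is $\gamma$. The middle levels are trivial: $\gamma$ has minimal period, and a plane in $\R\times L$ asymptotic to $\gamma$ would give a line on $S$ through the maximum of $\phi$. The bottom level is a simple plane, which generically misses all spheres. Gluing gives
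$$\psi_K=\sum_A\langle\mathrm{pt}\rangle^X_{\sigma+A}\,q^{c\cdot A-1}.$$

\emph{Step 2: the mirror map.} The manifold $X$ is toric and $c_1(X)=2D_\infty$ is nef. Let $\beta$ be a curve class of degrees $(i,j,k)$ on the nef basis $(p_1,p_2,p_3)=(\ell,f,D_\infty)$. It meets the toric divisors $\ell,f,f,e,D_\infty,D_0$ with multiplicities $i,j,j,i-j,k,k-2i-j$. Givental's theorem \cite{Gi} says that, after a change of variables $y\mapsto q$, the small $J$-function equals
$$e^{\sum p_s\log y_s/z}\sum_\beta y_1^iy_2^jy_3^k\prod_{Z\text{ toric}}\frac{\prod_{n\le0}(Z+nz)}{\prod_{n\le Z\cdot\beta}(Z+nz)} .$$
Each summand is divisible by every $Z$ with $Z\cdot\beta<0$, and is homogeneous of degree $-2k$ in $z$ and the divisors. So the coefficient of $z^{-1}$ in the sum has the form $-g(y_1,y_2)D_0$, and the change of variables is
$$q_1=y_1e^{2g},\qquad q_2=y_2e^{g},\qquad q_3=y_3e^{-g}.$$
Only $\beta=\sigma$ contributes to the $H^0$-part of the coefficient of $z^{-2}$. Therefore $\sum_\beta\langle\mathrm{pt}\rangle_\beta\, q_1^iq_2^jq_3^k=y_3=q_3e^g$. Now put $y_1=y^2$ and $y_2=y$, so that $q_1=q^2$ and $q_2=q$ with $q=ye^g$. We obtain $\psi_K=e^g/q=1/y$.

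\emph{Step 3: Batyrev's relations.} Set
$$\tilde\ell=\ell-(y_1\partial_{y_1}g)D_0,\quad \tilde f=f-(y_2\partial_{y_2}g)D_0,\quad \tilde e=\tilde\ell-\tilde f,\quad \tilde D=D_\infty-2\tilde\ell-\tilde f .$$
These are the Batyrev elements. By \cite{Gi}, in the form given in \cite[\S3]{GI}, they satisfy
$$\tilde\ell*\tilde e=y_1\tilde D*\tilde D,\qquad \tilde f*\tilde f=y_2\,\tilde e*\tilde D,\qquad D_\infty*\tilde D=y_3 .$$
Set $y_3=0$, which retains exactly the spheres in $K$, and specialize $y_1,y_2$ as above. Let $u_0,u_1,u_2,u_3$ be the integrals over $X$ of $\tilde D^{*3}$, $\tilde D*\tilde\ell*\tilde e$, $\tilde D*\tilde\ell*\tilde f$ and $\tilde D*\tilde f*\tilde f$. Since $\tilde D*\tilde D=-\tilde D*(2\tilde\ell+\tilde f)$, the relations give
$$u_0=4u_1+8u_2+u_3,\qquad u_1=y^2u_0,\qquad u_3=-y(2u_1+u_2-u_3).$$
Hence $(8-9y)u_2=(1-y-4y^2+6y^3)u_0$ and $(8-9y)u_3=-(y+12y^3)u_0$. By the divisor axiom, $\int_X D_\infty*\tilde\ell*\tilde f=\ell\cdot f=1$. As $D_\infty=\tilde D+2\tilde e+3\tilde f$, this reads $1=u_2-2y^2(2u_2+u_3)+3yu_1$. Therefore
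$$u_0=\frac{8-9y}{1-y-8y^2+36y^3-11y^4}=\frac{\psi_K^3P(\psi_K)}{\Delta(\psi_K)} .$$
Finally, $\tilde D=\frac{d\log q}{d\log y}D_0$. So $h=-D_0=(\theta\psi_K/\psi_K)\tilde D$, and $\kappa=(\theta\psi_K/\psi_K)^3u_0$.
\end{proof}

\section{Symplectic cohomology of the reference filling}\label{s3}

\subsection{Symplectic cohomology}
We use the conventions of \cite[\S3.1]{Z2}. Hamiltonians vanish on the domain $W$, bend in a very thin collar, and are linear beyond it. A non-degenerate Reeb orbit $\beta$ gives two generators $\check\beta$ and $\hat\beta$, with action close to minus its period and with \emph{degrees}
$$|\check\beta|=3-\mu(\beta),\qquad|\hat\beta|=2-\mu(\beta).$$
Here $\mu$ is computed in the boundary. If $c_1(W)\ne0$, the differential need only respect the degree modulo $2$. Subscripts denote ranges of periods, so there is an exact sequence
$$\cdots\to H^*(W)\to SH^*_{<a}(W)\to SH^*_{(0,a)}(W)\xrightarrow{\ \delta\ }H^{*+1}(W)\to\cdots .$$
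A class $\eta\in H^*_c(W)$ acts by counting Floer cylinders with $u(0,0)$ on a cycle dual to $\eta$, and
\begin{equation}\label{eq:module}
\delta(\eta\cap x)=\pm\,\eta*\delta(x).
\end{equation}
For aspherical $W$, the product $*$ is the cup product. The pair-of-pants product maps $SH_{<a}\otimes SH_{<a'}$ to $SH_{<a+a'}$, and the image of $1\in H^0(W)$ acts as the continuation map.

Symplectic $6$-manifolds are semipositive, so classical transversality suffices and all counts are integers. When $W$ is not exact, we define the action using a Liouville form $\tilde\lambda$ that is cut off monotonically in a collar of the non-exact region, as in \cite{MR}. On that collar the Hamiltonians are constant and $J$ is cylindrical, so $d\tilde\lambda$ is non-negative on complex lines. The action filtration and the integrated maximum principle \cite{AS} then work as in the exact case.

In the next lemma, $A\subset B$ are six-dimensional domains with a common Liouville form, and their boundaries may touch. The form is defined either everywhere, or outside a small disk bundle around $S$ that lies in the interior of $A$ or of $B\setminus A$. We call a Reeb orbit \emph{shared} if $\partial A=\partial B$ near it.

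\begin{lemma}\label{lem:transfer}
Suppose that the orbits of $\partial A$ and $\partial B$ with period in $(b,a)$ are non-degenerate, and that those with $\mu\le6$ are shared. If $c_1(B)=0$, the Viterbo transfer $SH^j_{(b,a)}(B)\to SH^j_{(b,a)}(A)$ is an isomorphism for $j\ge-2$. If $\pi_1(A)\to\pi_1(B)$ is injective, the same holds with only contractible orbits considered throughout.
\end{lemma}

\begin{proof}
The radial coordinates satisfy $r_A\ge r_B$. Let $H=\chi(r_B)$ have slope $a$. Let $H'$ equal $\chi(r_A)$ for $r_A\le2$, then increase its slope to about $2a$, level off at $r_A=\rho$, and resume slope $a$ at $r_B=\rho+1$. For large $\rho$ we have $H'\ge H$, and all orbits of $H'$ outside $\{r_A\le3\}$ have positive action. By the integrated maximum principle, the quotient by these orbits is a Floer complex of $A$. The transfer is the monotone continuation from $H$ to $H'$ followed by the projection \cite[\S5]{CO}.

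Near the Hamiltonian orbits coming from shared Reeb orbits we have $H=H'$. We use the same perturbations there and keep the homotopy constant. A continuation trajectory between two such generators of equal action is constant, and constant trajectories are regular. So in degrees at least $-3$ the chain map is triangular with diagonal entries $\pm1$.
\end{proof}

\subsection{The attaching sphere}
Since $c_1(L)=0$, the $h$-principle for Legendrian immersions \cite{CE} gives a generic embedded Legendrian sphere $\Lambda_0\subset L$ generating $H_2(L;\Z)$. We will attach a handle along a stabilization of $\Lambda_0$. Two auxiliary Liouville domains will let us understand the new orbits.

The first is the subcritical domain
$$M=\{p^2+|w_1|^2+\sqrt2\,|w_2|^2\le1\}\subset T^*S^1\times\C^2 .$$
Its Reeb flow preserves $p$, $|w_1|$ and $|w_2|$. On the set $\{p>0,\ w_1w_2\ne0\}$ it has no closed orbit and moves positively around $S^1$. Place a standard Legendrian unknot in a small flow box in this set. It has one chord in the box, and all its other chords have positive winding number around $S^1$. We perturb $\partial M$, away from an invariant neighborhood of the unknot, so that its closed orbits are non-degenerate.

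For the second, identify neighborhoods of $\Lambda_0$ in $K$ and of the unknot in $M$ with a neighborhood of $S^2\times\{(1,0)\}$ in
$$\big(T^*S^2\times\{(r,z):r\le1\},\ \lambda_{\rm can}+r\,dz\big).$$
Take a small convex disk $G\subset\{r\le1\}$ that meets $r=1$ in a segment around $z=0$ of length less than the area of $G$. By Stokes' theorem, $r\,dz$ has positive integral over the rest of $\partial G$. So we can make it positive along $\partial G$ by adding the differential of a function with compact support in $\{r<1\}$. We also cut this function off in the cotangent direction. Let $U$ be the product of $G$ with a small disk cotangent bundle, with corners rounded. After this exact change of the Liouville forms, $U$ is a subdomain of both $K$ and $M$.

The boundaries $L$, $\partial M$ and $\partial U$ share a neighborhood $O$ of the zero section in $J^1S^2$. We call a Reeb chord of a Legendrian in $O$ \emph{short} if it stays in $O$, and \emph{long} otherwise. Chords are graded as in Legendrian contact homology.

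\begin{lemma}\label{lem:leg}
There are $0<b<\frac1{100}$ and a generic Legendrian sphere $\Lambda\subset O$, homotopic to the zero section, with the following properties.
\begin{enumerate}
\item Short chords have degree $1$ or $2$ and length less than $b/7$. Long chords and closed orbits in $L$, $\partial M$ and $\partial U$ have length greater than $b$.
\item In $L$, long chords of length at most $6$ have degree at least $7$.
\item In $\partial M$, the sphere $\Lambda$ is loose. All chords have non-negative winding number, and long chords of winding number zero have degree at least $7$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the finitely many chords of $\Lambda_0$ in $L$ of length at most $6$, together with the chord of the unknot in the flow box. We may assume that their endpoints in $S^2$ are distinct. Choose a closed annulus separating their terminal points from their initial points.

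Take a Legendrian arc in $J^1[0,1]$, equal to the zero section near its ends, whose Lagrangian projection has $n$ small kinks turning the same way and no other double points. Each kink gives a chord of degree $1$. Over the annulus, replace the zero section by the product of this arc with $S^1$, and scale the fibers of $J^1S^2$ by $s>0$. This is a stabilization, so it is loose for small $s$ \cite{Mu}. Its short chords form $n$ circles and have length $O(s)$. A small generic perturbation turns them into chords of degrees $1$ and $2$.

As $s\to0$, the long chords considered in (2) and (3) converge to chords of the zero section from the finite list above. These are isolated and have no endpoint on the annulus, so for small $s$ the two sets of chords coincide. The Maslov potential jumps by $\pm2n$ across the annulus, the sign depending on the direction of the kinks. With the right sign, each listed chord has its degree raised by $2n$, and we take $n$ large. Finally, the lengths of long chords and of closed orbits are bounded below independently of $s$. We choose $b$ below this bound and then take $s$ small.
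\end{proof}

\subsection{The surgery}
We use the following description of Reeb orbits after surgery, stated for contact $5$-manifolds. It concerns only the contact boundary and the handle.

\begin{theorem}[{\cite{BEE}, \cite[Theorem 1.2]{Ek}; see also \cite{La}}]\label{thm:BEE}
Let $\Lambda\subset\partial A$ be a generic Legendrian sphere. Attaching Weinstein handles of width $\epsilon$ along $\Lambda$ gives a nested family of domains $A_\epsilon$ with the following property. Let $a>0$ be generic. For all small $\epsilon$, the Reeb orbits of $\partial A_\epsilon$ of period less than $a$ are
\begin{itemize}
\item those of $\partial A$, near which the boundary is unchanged;
\item one non-degenerate orbit for each cyclic word of chords of total length less than $a$.
\end{itemize}
The orbit of a word lies near its chords and the handle. Its period tends to the total length, and its Conley--Zehnder index is the sum of the degrees of the chords.
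\end{theorem}

Fix a generic $a\in(5.1,5.9)$, take $b$ generic, and let $\epsilon$ be small. We define
$$V=K_\epsilon,\qquad\Sigma=\partial V.$$
Surgery on a generator of $H_2(L;\Z)$ produces a homotopy sphere, so $\Sigma$ is diffeomorphic to $S^5$ \cite{Sm}. The domain $V$ is a strong filling with $c_1(V)=0$, and $h$ spans $H^2(V;\Q)$. By the maximum principle all holomorphic spheres in $V$ lie in $K$, so $\int_Vh*h*h=\kappa$. Curves $u$ in $K$ and $V$ are weighted by $q^{h\cdot u}$, and the Floer complexes are defined over $\Z((q))$.

\begin{proposition}\label{prop:ranks}
With coefficients in $\Q((q))$, the following hold for $j\ge-1$.
\begin{enumerate}
\item $SH^j_{(0,b)}(V)$ has dimension one for $j=2$ and vanishes otherwise.
\item $SH^j_{(0,a)}(V)$ has dimension one for $j=-1,1,3$ and vanishes otherwise. Moreover, $\delta\ne0$ in degree $-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
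(1) Below period $b$, the orbits of $\partial V$, $\partial U_\epsilon$ and $\partial M_\epsilon$ are the same words in short chords. We apply Lemma \ref{lem:transfer} to $U_\epsilon\subset V$ and to $U_\epsilon\subset M_\epsilon$. This reduces the claim to the same statement for $M_\epsilon$.

We consider only contractible loops in $M$ and $M_\epsilon$. By Lemma \ref{lem:leg}, a contractible word with $\mu\le6$ consists of at most six short chords, so its length is less than $b$. Choose $a_i\to\infty$ and $\epsilon_i\to0$ as in Theorem \ref{thm:BEE}. By Lemma \ref{lem:transfer}, the transfer
$$SH^j_{(b,a_i)}(M_{\epsilon_i})\to SH^j_{(b,a_i)}(M)$$
is an isomorphism for $j\ge-2$. The domains $M$ and $M_\epsilon$ are flexible, so their symplectic cohomology vanishes \cite[Theorem 3.2]{MS}. Hence $SH_{<a_i}(M_{\epsilon_i})$ and $SH_{<a_i}(M)$ have zero direct limit. The group $SH_{<b}(M_\epsilon)$ is independent of small $\epsilon$, because $b$ is never a period.

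Passing to the limit in the long exact sequences, we find that the transfer
$$SH^j_{<b}(M_\epsilon)\to SH^j_{<b}(M)=H^j(M)$$
is an isomorphism for $j\ge-1$. It extends the restriction $H^j(M_\epsilon)\to H^j(M)$. Thus $SH^j_{(0,b)}(M_\epsilon)\cong H^{j+1}(M_\epsilon,M)$, as claimed.

(2) We have $SH^*(K)=0$: rotating the fibers gives an automorphism of non-zero degree \cite{Ri,MR}, while the degrees of the generators are bounded above. By \eqref{eq:cz}, it follows that $SH^j_{(b,a)}(K)\cong H^{j+1}(K)$ for $j\ge-2$. By Lemma \ref{lem:leg}, Lemma \ref{lem:transfer} applies to $K\subset V$ in the range $(b,a)$. We obtain an exact sequence
$$SH^j_{(0,b)}(V)\to SH^j_{(0,a)}(V)\to H^{j+1}(K)\to SH^{j+1}_{(0,b)}(V)\to\cdots,$$
whose second map is $\delta$ followed by restriction. The non-zero Betti numbers of $K$ are $1,2,1$, in degrees $0,2,4$. For $j=1$ the second map factors through the one-dimensional space $H^2(V)$, so $H^2(K)\to SH^2_{(0,b)}(V)$ is non-zero. The claim now follows from (1).
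\end{proof}

\section{Symplectic cohomology of fillings of $\Sigma$}\label{s4}

\subsection{Generators and planes}
Let $C$ be the graded $\Q$-vector space spanned by the generators from orbits of $\Sigma$ of period less than $a$. All these orbits have $\mu\ge0$, with equality only for $\gamma$. Hence $C^j=0$ for $j>3$, and $C^3=\Q\check\gamma$.

In degrees at least $-2$, give the generators from $\gamma_p^k$ the \emph{weight} $w=k$. The other generators in these degrees have period less than $b$. We give them weight zero and denote their span by $T$. By \eqref{eq:cz}, the generators of positive weight are as follows.
\begin{equation}\label{eq:table}
\begin{array}{c|ccccc}
\text{degree}&-1&0&1&2&3\\\hline
\text{weights}&1,2,2,3&1,1,2&1,1,2&1&1
\end{array}
\end{equation}

Fix a generic cylindrical almost complex structure on $\R\times\Sigma$. A curve there whose only positive end is $\gamma$ is somewhere injective and has index at most zero. It is therefore the trivial cylinder. Consequently, planes asymptotic to $\gamma$ in a filling cannot break.

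\begin{lemma}\label{lem:shift}
The count of rigid planes in $\widehat V$ asymptotic to $\gamma$ is $\psi_K+m$ for some $m\in\Z$.
\end{lemma}

\begin{proof}
Stretch the neck along $L$. The contact forms on $L$ and $\Sigma$ agree near $\gamma$, which has minimal period in $L$. By Stokes' theorem, the component in the cobordism either has no negative end, or has zero energy and is the trivial cylinder over $\gamma$, which is regular. The second case contributes $\psi_K$. The first contributes a finite count of planes that miss $S$, and hence an integer.
\end{proof}

From now on, $W$ is either $V$ with its class $h$, or an aspherical filling of $\Sigma$ with any chosen class $h\in H^2_c(W;\Z)$. Curves are weighted by $q^{h\cdot u}$. We define $\psi_W$ by declaring that $\psi_W+m$ is the count of rigid planes in $\widehat W$ asymptotic to $\gamma$. Then $\psi_V=\psi_K$. If $W$ is aspherical, all these planes have the same energy, so $\psi_W\in\Z[q^{\pm1}]$.

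For $\eta\in H^*_c(W;\Q)$, let $v(\eta)$ be the count of planes asymptotic to $\gamma$ with a marked point on a cycle dual to $\eta$, taken over all classes in which this count is zero-dimensional. By the choice of weights,
\begin{equation}\label{eq:divisor}
v(h)=\theta\psi_W .
\end{equation}

\subsection{Leading terms}
The following statement replaces the independence of fillings in \cite[\S3, \S4]{Z2}.

\begin{proposition}\label{prop:universal}
There are $\Q[\psi]$-linear maps $D,N\colon C[\psi]\to C[\psi]$ of degrees $1$ and $2$, a map $E\colon C^{-1}[\psi]\to\Q[\psi]$ and an integer $\nu$, all independent of $W$, with the following properties. For suitable choices on $W$, and with $\psi=\psi_W$:
\begin{enumerate}
\item the differential $d$ is $D$ plus terms that raise the degree by at least $3$;
\item the map $\eta\cap$ is $\pm v(\eta)N$ plus terms that raise the degree by at least $3$;
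\item the $H^0$-component of $\delta$ is $E$ on $C^{-1}$ and vanishes in higher degrees;
\item $\int_W\delta(\check\gamma)\,\eta=\pm\nu\,v(\eta)$.
\end{enumerate}
The extra terms in (1) vanish if $c_1(W)$ is torsion. The entry from $x$ to $y$ has degree in $\psi$ at most $w(x)-w(y)$ for $D$, and at most $w(x)-w(y)-1$ for $N$. Also, $\deg E(x)\le w(x)$.
\end{proposition}

\begin{proof}
Stretch the neck along a copy of $\Sigma$ just below the support of the Hamiltonian. We place the point constraint for (3) above the neck, and the cycle dual to $\eta$ below it. Consider a limiting building \cite{BEHWZ}.

By Stokes' theorem, every non-constant component of the top level has a positive end. So the top level is a possibly broken Floer cylinder or plane, with negative punctures at orbits $\beta_i$. In (2) and (4) the marked point descends to the bottom level, so one of the punctures sits at its fixed position. We take $J$ generic and time-dependent near the Hamiltonian orbits, which makes all top-level curves regular. For input $x$ and output $y$, their expected dimensions in the four cases are
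$$|y|-|x|-1-\sum\mu(\beta_i),\quad |y|-|x|-2-\sum\mu(\beta_i),\quad -|x|-1-\sum\mu(\beta_i),\quad 3-|x|-\sum\mu(\beta_i).$$
These numbers must be non-negative. Together with parity, this gives the stated restrictions on degrees. In the leading degree it also forces the top level to be unbroken and rigid, with every $\beta_i$ equal to $\gamma$.

In that case the middle levels are trivial, and the bottom level consists of planes asymptotic to $\gamma$, one of which is constrained in (2) and (4). The planes are simple, hence regular for generic $J$. Their constrained indices add up to zero, so each is rigid. There are no sphere bubbles: an aspherical filling has no spheres, and in $V$ rigid planes generically miss them. Conversely, each such building is regular and glues uniquely, as in \cite{BO}.

Accordingly, we define $D$, $N$, $E$ and $\nu$ by counting rigid top-level curves with unordered free punctures at $\gamma$, each free puncture contributing a factor $\psi+m$. These counts do not involve $W$. By Stokes' theorem, the total number of punctures is at most the difference of the periods, up to a small error. Weights and periods differ by at most $0.05$, so this number is at most $w(x)-w(y)$ for a cylinder and at most $w(x)$ for a plane. This gives the bounds on degrees and shows that $\nu$ is constant.

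For aspherical $W$, the energy is bounded and one long neck suffices. For $V$, the argument gives the formulas modulo a prescribed power $q^k$ for all sufficiently long necks. It also shows that such necks admit no non-constant Floer cylinder of index at most zero below that order. Hence the continuation map between two such necks, taken in small steps, is the identity modulo $q^k$. Along a sequence with $k\to\infty$, the compositions converge over $\Z[[q]]$. The limit identifies the filtered Floer complex of $V$ with $(C,D(\psi_K))$. We transport $\delta$ by this isomorphism. Formulas (3) and (4), and \eqref{eq:module} with $v(h)N$ in place of $h\cap$, pass to the limit.
\end{proof}

Let $x$ be a $d$-cycle supported in degrees at least $-1$, with component $x_0$ in degree $-1$. Let $\eta\in H^*_c(W;\Q)$ be homogeneous. Then $\eta\cap\eta\cap x=\pm v(\eta)^2N^2x_0$, because $C$ vanishes above degree $3$. We identify $C^3$ with $\Q$, apply $\delta$, and pair with $\eta$. By \eqref{eq:module}, we get
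\begin{equation}\label{eq:cubic}
E(x_0)\int_W\eta*\eta*\eta=\pm\,\nu\,(N^2x_0)\,v(\eta)^3 .
\end{equation}
The components of $\delta(x)$ of positive degree do not contribute, since $\eta^3$ is zero or has top degree.

\subsection{The universal polynomials}
The series $\psi_K$ is transcendental over $\Q$. So identities and ranks over $\Q(\psi)$ can be read off from $V$. In particular $D^2=0$, and $N$ is a chain map up to sign, since $\theta\psi_K\ne0$.

\begin{proposition}\label{prop:poly}
\leavevmode
\begin{enumerate}
\item There is $x_0\in C^{-1}[\psi]$ with $Dx_0=0$, $E(x_0)=\Delta$ and $\nu N^2x_0=\pm P$.
\item The map $D\colon C^1[\psi]\to C^2[\psi]$ is surjective, and $D$ vanishes on $C^2[\psi]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Say that a chain has \emph{height} at most $k$ if the coefficient of each generator $x$ has degree at most $k-w(x)$. Then $D$ does not raise the height, $N$ lowers it by one, and the height bounds the degree of $E$.

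The subspace $T$ is a subcomplex with constant differential. Its cohomology is given by Proposition \ref{prop:ranks}(1). So $T'=T^{\le1}\oplus DT^1$ is acyclic in degrees at least $-1$. The quotient $\bar C=C[\psi]/T'[\psi]$ has the same cohomology as $C[\psi]$ in those degrees. It has as a basis the generators in \eqref{eq:table}, together with one generator of weight zero in degree $2$. Its ranks in degrees $-1,\dots,3$ are therefore $4,3,3,2,1$. By Proposition \ref{prop:ranks}(2), the four differentials between these degrees have ranks $3,0,2,0$ over $\Q(\psi)$. In particular, $D$ vanishes on $C^2[\psi]$.

(1) The signed $3\times3$ minors of $\bar C^{-1}\to\bar C^0$ form a non-zero cycle. The minor omitting $x$ has degree at most $(8-w(x))-4$, so this cycle has height at most $4$. Viewed in $C[\psi]$, its differential is a cycle in $T^0[\psi]$ of degree at most $4$ in $\psi$. Since $H^0(T)=0$, we can correct it by an element of $T^{-1}[\psi]$ to a cycle $x_0$ of height at most $4$.

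The class of $x_0$ spans the cohomology in degree $-1$ over $\Q(\psi)$, so $E(x_0)\neq0$ by Proposition \ref{prop:ranks}(2). Compare \eqref{eq:cubic} for $W=V$ and $\eta=h$ with Proposition \ref{prop:yukawa}. Using \eqref{eq:divisor}, we obtain
$$E(x_0)\,P=\pm\,\nu\,(N^2x_0)\,\Delta\qquad\text{in }\Q[\psi].$$
Thus the irreducible quartic $\Delta$ divides $E(x_0)$, which has degree at most $4$. Rescaling $x_0$ proves (1).

(2) Let $y=Nx_0$, with image $\bar y\in\bar C^1$. Let $z$ be the generator of degree $1$ and weight $2$. By the bounds on degrees, $Nz$ is a constant and $N$ kills all other generators of degree $1$. So by (1), the coefficient of $z$ in $y$ is a non-zero constant multiple of $P$.

We claim that $P$ does not divide $\bar y$. Otherwise $[y]=P[y']$ for a cycle $y'\in C^1[\psi]$. Let $\mathcal R=\Z((q))\otimes\Q$. By \eqref{eq:module},
$$\Delta(\psi_K)\,h=h*\delta(x_0)=\pm(\theta\psi_K)\,P(\psi_K)\,\delta(y')\qquad\text{in }H^2(V;\mathcal R)=\mathcal Rh .$$
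The series $qP(\psi_K)\in\Z[[q]]$ has constant term $8$ and odd linear coefficient. By Hensel's lemma it has a root $q_0\ne0$ in $2\Z_2$. Evaluation at $q_0$ is a ring homomorphism from $\mathcal R$ to the $2$-adic numbers, and it sends $\psi_K$ to $9/8$. The displayed identity then gives $\Delta(9/8)=0$, which is false.

So the coefficients of $\bar y$ have no common factor, and $\bar y$ generates the kernel of $\bar C^1\to\bar C^2$. The signed $2\times2$ minors of this map form a non-zero element $g\bar y$ of the kernel, with $g\in\Q[\psi]$. The minor omitting $z$ has degree at most $(1+1)-(1+0)=1$, so $g$ is constant. Hence the minors generate the unit ideal, and $\bar C^1\to\bar C^2$ is surjective. Since $T'\cap C^2=DT^1$, the claim follows.
\end{proof}

\section{Non-existence of aspherical fillings}\label{s5}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The sphere $\Sigma$ is strongly filled by $V$. Suppose that $W$ is a connected aspherical filling.

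For any choice of $h$, evaluate the chain $x_0$ of Proposition \ref{prop:poly} at $\psi_W$. By Proposition \ref{prop:universal}(1) and parity, $dx_0$ has degree $2$, and $d=D$ in degree $1$. By Proposition \ref{prop:poly}(2), we can add a chain of degree $1$ to $x_0$ and obtain a $d$-cycle $x$. Then \eqref{eq:cubic} becomes
\begin{equation}\label{eq:final}
\Delta(\psi_W)\int_W\eta^3=\pm P(\psi_W)\,v(\eta)^3 .
\end{equation}

First take $h=0$ and rational coefficients. Then $\psi_W$ is an integer, so $\Delta(\psi_W)$ and $P(\psi_W)$ are odd. The $H^0$-component of $\delta(x)$ is $\Delta(\psi_W)$, so $\delta(x)$ is invertible in $H^*(W;\Q)$.

\emph{Step 1: $v$ is not identically zero.} Suppose that it is. Then $\delta(\check\gamma)=0$, by Proposition \ref{prop:universal}(4) and Poincar\'e duality. For each $\eta\in H^*_c(W;\Q)$, the cycle $\eta\cap x$ lies in $C^2\oplus\Q\check\gamma$, and $C^2$ consists of boundaries. So $\eta\,\delta(x)=0$ by \eqref{eq:module}, and $\eta$ maps to zero in $H^*(W;\Q)$. As $\partial W$ is a sphere, every class of positive degree comes from $H^*_c(W;\Q)$. Hence $W$ is a rational homology ball.

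In particular $c_1(W)$ is torsion, so $d=D$. By Proposition \ref{prop:poly}(2), $\check\gamma$ is non-zero in $SH^3_{(0,a)}(W)$. Since $\delta(\check\gamma)=0$, it lifts to a class $\tilde\gamma\in SH^3_{<3/2}(W)$. By \eqref{eq:table}, the cycle $x$ involves only periods less than $7/2$, so the unit vanishes in $SH^0_{<7/2}(W)$. Multiplying by the unit, we see that $\tilde\gamma$ vanishes in $SH^3_{<5}(W)$. Since $a>5$, this is a contradiction.

\emph{Step 2: the differential equation.} Choose a homogeneous integral class $\eta$ with $v(\eta)\ne0$. By \eqref{eq:final}, $\int_W\eta^3\ne0$, so $\eta$ has degree $2$. Now take $h=\eta$ and coefficients in $\Q(q)$. By \eqref{eq:divisor}, the Laurent polynomial $\theta\psi_W$ is non-zero at $q=1$. Thus $\psi_W$ is not constant, and \eqref{eq:final} is equation \eqref{eq:ode}, with $\int_Wh^3\ne0$.

A non-constant Laurent polynomial omits at most one value on $\C^*$, and $\Delta$ has four distinct roots. So there is $q_1\in\C^*$ at which $\psi_W$ takes a root of $\Delta$ as its value, say with multiplicity $k\ge1$. This root is not a root of $P$. The two sides of \eqref{eq:ode} therefore vanish at $q_1$ to orders $k$ and $3(k-1)$. This gives $2k=3$, a contradiction.
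\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) Attaching a $3$-handle induces a surjection on $\pi_2$. So an aspherical filling of $L$ would give one of $\Sigma$.

(2) By Smale \cite{Sm}, a simply connected spin $5$-manifold $Y$ is determined by $H_2(Y;\Z)$, which has the form $\Z^r\oplus\Gamma\oplus\Gamma$ with $\Gamma$ finite. Take a wedge of $2$-spheres and Moore spaces $S^2\cup_ke^3$ whose second homology is $\Z^r\oplus\Gamma$. Each Moore space is the suspension of a $2$-complex, so the wedge embeds in $\R^6$. Let $F$ be its regular neighborhood. Then $\partial F$ is simply connected and spin, and Alexander duality gives $\partial F\cong Y$.

Give $F$ the flexible Weinstein structure in the almost complex class induced from $\C^3$ \cite{CE}. By the embedding theorem of Eliashberg and Murphy \cite[\S7]{EM}, a rescaled copy of $F$ embeds symplectically in a Darboux ball. Place this ball in the cylindrical end of $\widehat V$, and join $F$ to $V$ by a Weinstein $1$-handle along an arc. The resulting domain strongly fills $\Sigma\#\partial F\cong Y$. Since $H^1(Y;\R)=0$, the region between it and a high level of the cylindrical end is an exact cobordism to $\Sigma$. An exact filling of $\Sigma\#\partial F$ would therefore extend to one of $\Sigma$, contradicting Theorem \ref{thm:main}.
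\end{proof}

\end{document}
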